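\documentclass[11pt,reqno,oneside]{amsart}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\df}{\mathrm{d}}
\newcommand{\dif}[1]{\,\mathrm{d}{#1}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
\allowdisplaybreaks
\numberwithin{equation}{section}

\title[Inverse spectral problem for potentials]{The inverse spectral problem for potentials on closed manifolds with a generic metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

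\begin{document}

\begin{abstract}
We study whether the eigenvalues of $-\Delta_g+q$ on a closed Riemannian manifold determine the potential $q$. By work going back to Guillemin and Kazhdan, they do if $g$ is an Anosov metric with simple length spectrum. We prove that on every closed manifold of dimension at least two, and for every integer $r\ge 1$, a generic $C^r$ metric has this property for all complex $C^r$ potentials. A generic smooth metric has it for all Gevrey potentials. The proof rests on a trace formula for metrics with a small, rapidly oscillating conformal factor.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Let $M$ be a closed connected smooth manifold of dimension $n\ge 2$. For a Riemannian metric $g$ and a continuous function $q\colon M\to\Cx$, consider the eigenvalue problem
\begin{equation}\label{eq:eig}
H_{g,q}u:=(-\Delta_g+q)u=\lambda u\quad\text{in } M.
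\end{equation}
We define $H_{g,q}$ by its sesquilinear form on $H^1(M)$, so that $g$ only needs to be continuous. The spectrum consists of eigenvalues $\lambda_j(g,q)$, which we repeat according to algebraic multiplicity. We ask whether this single sequence determines $q$ when $g$ is known.

Two potentials $q_1,q_2$ are \emph{isospectral} on $(M,g)$ if $H_{g,q_1}$ and $H_{g,q_2}$ have the same eigenvalues with the same multiplicities. We call them \emph{almost isospectral} if this holds after finitely many entries are removed from each list. For $r\in\{1,2,\dots,\infty\}$ let $\mathcal M^r$ be the space of $C^r$ metrics on $M$ with the $C^r$ topology. This is a Baire space, so its residual subsets are dense. For noninteger $s>0$ the symbol $C^s(M)$ denotes the H\"older space. All potentials may be complex valued.

The first theorem answers the question for generic metrics of any finite smoothness. It has no hypothesis on the topology, the curvature or the geodesic flow.

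\begin{theorem}\label{thm:main}
Let $r\ge1$ be an integer. There is a residual set $\mathcal R^r\subset\mathcal M^r$ with the following property. If $g\in\mathcal R^r$, and if $q_1,q_2\in C^s(M)$ with $s>r-1$ are almost isospectral on $(M,g)$, then $q_1=q_2$.
\end{theorem}

\begin{remark}
The set $\mathcal R^r$ does not depend on the potentials. The theorem covers every pair of $C^r$ potentials, with no smallness or genericity condition on them.

The statement is false for $n=1$. Every metric on the circle has rotations, and there are also large isospectral families of noncongruent potentials \cite{MT76}. For $n\ge2$ some metrics have to be excluded too, such as those with a nontrivial isometry and those in the examples recalled below.
\end{remark}

Uniqueness follows from a formula that recovers $q$ from linear statistics of the eigenvalues.

\begin{theorem}\label{thm:rec}
The set $\mathcal R^r$ can be chosen so that the following holds. Given $g\in\mathcal R^r$, $s>r-1$ and $x\in M$, there are rational functions $f_k$, converging to zero uniformly on bounded subsets of $\Cx$, such that
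\begin{equation}\label{eq:rec}
q(x)=\lim_{k\to\infty}\Big(\sum_j f_k(\lambda_j(g,q))-\sum_j f_k(\lambda_j(g,0))\Big)
\end{equation}
for all $q\in C^s(M)$. The convergence is uniform on bounded subsets of $C^s(M)$.
\end{theorem}

Next we turn to smooth metrics. We call $\mathcal Q\subset C^\infty(M)$ \emph{admissible} if it is a countable union of bounded subsets of $C^\infty(M)$. An example is the union of all Gevrey classes for a fixed real-analytic structure on $M$. This class contains all real-analytic functions.

\begin{theorem}\label{thm:smooth}
For every admissible class $\mathcal Q$ there is a residual set $\mathcal R_{\mathcal Q}\subset\mathcal M^\infty$ such that if $g\in\mathcal R_{\mathcal Q}$ and $q_1,q_2\in\mathcal Q$ are almost isospectral on $(M,g)$, then $q_1=q_2$.
\end{theorem}

We do not know whether one residual set of smooth metrics works for all smooth potentials at once. Our method does not decide this, since it requires the potential to be less than one derivative rougher than the metric.

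Finally, a bound on the oscillation of $q_1-q_2$ gives uniqueness on an open set of metrics. Such a set contains smooth and real-analytic metrics.

\begin{theorem}\label{thm:open}
Let $r\ge1$ be an integer, $s>r-1$ and $B>0$. There is an open dense set $\mathcal U\subset\mathcal M^r$ such that if $g\in\mathcal U$, and if $q_1,q_2$ are isospectral on $(M,g)$ and satisfy
\begin{equation}\label{eq:freq}
\norm{q_1}_{C^s},\ \norm{q_2}_{C^s}\le B,\qquad \norm{q_1-q_2}_{C^s}\le B\norm{q_1-q_2}_{L^\infty},
\end{equation}
then $q_1=q_2$.
\end{theorem}

The last condition in \eqref{eq:freq} is a H\"older version of the frequency bound of Ma, Sahoo and Salo \cite{MSS22}. As in their work on the Calder\'on problem, which builds on Uhlmann and Wang \cite{UW21}, it serves to absorb the error made at a large fixed frequency. All four theorems remain true, with the same proofs, if $\mathcal M^r$ is replaced by the space of $C^r$ metrics conformal to a given smooth metric.

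Let us place these results among earlier ones. The surveys \cite{DH13,Zel14} contain many more references. Guillemin and Kazhdan \cite{GK80} proved that the spectrum determines a smooth potential on a negatively curved surface with simple length spectrum. They used the singularities of the wave trace to find the integrals of $q$ over closed geodesics, and then showed that these integrals determine $q$. The second step was extended to negatively curved manifolds of any dimension by Croke and Sharafutdinov \cite{CS98}, and to manifolds with Anosov geodesic flow by Dairbekov and Sharafutdinov \cite{DS03}. Dos Santos Ferreira and Florentin \cite{DF26} have recently treated magnetic potentials in this setting. Simplicity of the length spectrum is a generic condition, so these works give generic uniqueness among Anosov metrics. However, many manifolds, including all spheres and tori, have no Anosov metric \cite{Kli74}.

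Outside this class the known results are more limited. Isospectral sets of real potentials are compact in low dimensions \cite{Bru84,Don05}, and there are rigidity results for particular potentials on round spheres \cite{Gui81} and flat tori \cite{ERT84}. In the negative direction, there are noncongruent isospectral potentials on rectangular tori \cite{ERT84}, on some negatively curved surfaces \cite{Bro87}, and on spheres with suitable metrics \cite{GS03}. Nonzero complex potentials can be isospectral to zero \cite{GU83}. To our knowledge, no metric on a sphere or a torus was previously known for which the spectrum determines every smooth potential.

Our proof makes no use of closed geodesics. We multiply a smooth metric by a conformal factor that is very close to one and oscillates at wavelength comparable to $h$ inside a small ball. This factor acts as a weak Bragg reflector for waves of energy $h^{-2}$. We then examine the trace of a power of $(h^2H_{g,q}+\theta)^{-1}$ as a function of $\theta$. Most of its dependence on $q$ lies in terms that are combinations of powers of $\theta$. The reflection adds two further functions of $\theta$, both singular at $\theta=-1$, and the coefficient of the more singular one is an average of $q$ over the ball. A finite linear combination of traces isolates this coefficient.

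Singularities of this kind are known in solid state physics as Kohn anomalies \cite{Koh59}, and the functions involved are analogues of the heat trace form factors of Barvinsky and Vilkovisky \cite{BV90}. Smith and Zworski \cite{SZ16} and Smith \cite{Smi18} used the quadratic term of the heat trace to detect the regularity of a potential. We handle the local terms by the commutator expansion of Agmon and Kannai \cite{AK67}.

Section \ref{sec:prelim} collects standard facts on traces and semiclassical operators, and Section \ref{sec:local} deals with the local terms. In Section \ref{sec:proofs} we derive Theorems \ref{thm:main}--\ref{thm:open} from a trace formula, Theorem \ref{thm:trace}. This formula is proved in Section \ref{sec:trace}.

\section{Preliminaries on traces and semiclassical operators}\label{sec:prelim}

Throughout the paper we fix an integer $m>n/2$. We write $\mathfrak S_p$ for the Schatten classes, and we use H\"older's inequality in these classes and Lidskii's theorem \cite{Sim05}.

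\begin{lemma}\label{lem:cont}
Let $z>B>0$. If $g$ is a continuous metric and $q\in C(M)$ satisfies $\norm{q}_{L^\infty}\le B$, then $(H_{g,q}+z)^{-m}$ is of trace class and
\[
\tr (H_{g,q}+z)^{-m}=\sum_j(\lambda_j(g,q)+z)^{-m}.
\]
This quantity is holomorphic in $q$. It is continuous in $g$ for the $C^0$ topology, uniformly with respect to $q$.
\end{lemma}

\begin{proof}
Use a fixed smooth metric $g_0$ to define $L^2$, $H^1$ and its antidual $H^{-1}$. By Weyl's law the inclusion $\iota\colon H^1\to L^2$ belongs to $\mathfrak S_{2m}$. Define $L_{g,q}\colon H^1\to H^{-1}$ by
\[
\langle L_{g,q}u,w\rangle=\int_M\big(\langle\df u,\df\bar w\rangle_g+(q+z)u\bar w\big)\dif V_g .
\]
The real part of this form is coercive, uniformly in $q$ and locally uniformly in $g$. Hence $L_{g,q}^{-1}$ exists. In operator norm it is holomorphic in $q$ and continuous in $g$, uniformly in $q$. Since
\[
(H_{g,q}+z)^{-1}=\iota\, L_{g,q}^{-1}\,\iota^*\,\frac{\df V_g}{\df V_{g_0}},
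\]
the resolvent has the same properties with values in $\mathfrak S_m$. It remains to apply H\"older's inequality and Lidskii's theorem.
\end{proof}

We will use test functions given by finite sums
\begin{equation}\label{eq:test}
f(\lambda)=\sum_l c_l(\lambda+z_l)^{-m},\qquad c_l\in\Cx,\quad z_l>0.
\end{equation}
For such $f$ and for $\norm{q}_{L^\infty}<\min_l z_l$ we put
\[
\mathcal E_f(g,q):=\sum_jf(\lambda_j(g,q))-\sum_jf(\lambda_j(g,0)).
\]

For the rest of this section and in the next one, $g_0$ is a smooth metric. Norms, integrals and Schwartz kernels refer to $g_0$, and all $O(\cdot)$ estimates are for $h\to0^+$. Set
\[
P=-h^2\Delta_{g_0},\qquad R=R(\theta)=(P+\theta)^{-1},\qquad \theta\in[1,2].
\]
Let $H^\sigma_h$ be the Sobolev space with norm $\norm{(P+1)^{\sigma/2}u}_{L^2}$. Weyl's law gives $\tr R^m\le Ch^{-n}$. Writing $T=R^m(P+\theta)^mT$ we get
\begin{equation}\label{eq:schatten}
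h^n\norm{R}_{\mathfrak S_m}^m\le C,\qquad h^n\norm{T}_{\mathfrak S_1}\le C\norm{T}_{L^2\to H_h^{2m}}.
\end{equation}

Let $\Psi^d$ be the class of semiclassical pseudodifferential operators of order $d$ whose symbols have complete expansions in powers of $h$. By a \emph{regular} differential operator we mean one that has the local form $\sum a_\alpha(x;h)(h\partial)^\alpha$, with $a_\alpha$ smooth in $x$ and polynomial in $h$. The next lemma lists standard consequences of the calculus and of the elliptic parametrix construction, for which see \cite[Chapter 14]{Zwo12} and \cite[Appendix E]{DZ19}.

\begin{lemma}\label{lem:calc}
\begin{enumerate}[(a)]
\item One has $\Psi^d\Psi^{d'}\subset\Psi^{d+d'}$, and principal symbols multiply. A regular differential operator of order two with principal symbol at least $c(1+|\xi|^2)$, $c>0$, has an inverse in $\Psi^{-2}$ for small $h$.
\item Let $T\in\Psi^d$ with $d<-n$, and let $\sigma(T)$ be its principal symbol. Then $T$ is of trace class, its kernel $K_T$ is continuous, and $\tr(aT)=\int_M a(x)K_T(x,x)\dif V$ for $a\in C(M)$. There are $b_j\in C^\infty(M)$ such that for every $N$, uniformly in $x$,
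\[
h^nK_T(x,x)=\sum_{j<N}h^jb_j(x)+O(h^N),\qquad b_0(x)=(2\pi)^{-n}\int_{T_x^*M}\sigma(T)\dif\xi .
\]
If $T$ is a product of such pseudodifferential operators and one factor is a regular differential operator with coefficients supported in a compact set $K$, then $\supp b_j\subset K$.
\end{enumerate}
\end{lemma}

We also need two properties of H\"older functions.

\begin{lemma}\label{lem:holder}
Let $s>0$ be noninteger. The following estimates are uniform for $\norm{q}_{C^s}\le B$.
\begin{enumerate}[(a)]
\item Given $\delta\in(0,1)$, one can write $q=q^\flat+q^\sharp$, where $\norm{q^\sharp}_{L^\infty}=O(h^{\delta s})$ and $\norm{q^\flat}_{C^k}=O(h^{-\delta k})$ for all integers $k\ge0$.
\item If $b\in C^\infty(M)$, $S\in C^\infty(M;\R)$ and $\df S\neq0$ on $\supp b$, then $\int_M q\,b\,e^{\I S/h}\dif V=O(h^s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use a partition of unity and work in charts. For (a), convolve $q$ at scale $h^\delta$ with a test function of integral one whose moments of orders $1,\dots,\lfloor s\rfloor$ vanish. For (b), take $S$ as the first coordinate and integrate by parts $\lfloor s\rfloor$ times. This gives $h^{\lfloor s\rfloor}\int w e^{\I x_1/h}\dif x$, where $w$ has fixed compact support and is bounded in $C^{s-\lfloor s\rfloor}$. Finally,
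\[
2\int we^{\I x_1/h}\dif x=\int\big(w(x_1,x')-w(x_1+\pi h,x')\big)e^{\I x_1/h}\dif x=O(h^{s-\lfloor s\rfloor}). \qedhere
\]
\end{proof}

\section{Local terms in the resolvent trace}\label{sec:local}

The objects in this section depend on $h$ and possibly on a further parameter, which will later be the potential. All estimates are uniform in this parameter and in $\theta\in[1,2]$. Let
\[
\mathcal L_J:=\operatorname{span}\{\theta^{j/2}\,:\,j\in\Z,\ |j|\le J\}\subset C([1,2]).
\]
We call a family $\Phi(\theta;h)$ \emph{local} if for every $N$ there is a $J$ such that the distance in $C([1,2])$ from $\Phi(\,\cdot\,;h)$ to $\mathcal L_J$ is $O(h^N)$. Our aim is to show that coefficients varying on the scale $h^\delta$, for a fixed $\delta\in(0,1)$, contribute only local terms, even in the presence of one rough factor.

For $k\ge0$ let $\mathcal D^k$ be the class of differential operators that are independent of $\theta$ and have the local form
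\begin{equation}\label{eq:D}
\sum_{|\alpha|\le k}a_\alpha(x;h)(h\partial)^\alpha,\qquad \partial^\beta a_\alpha=O(h^{-\delta|\beta|})\ \text{ for all }\beta.
\end{equation}
Put $\mathcal D^k=\{0\}$ for $k<0$. These classes are closed under taking adjoints. By the Leibniz rule and duality, elements of $\mathcal D^k$ are uniformly bounded from $H_h^{\sigma+k}$ to $H_h^\sigma$ for each $\sigma\in\Z$. We also have
\begin{equation}\label{eq:comm}
\mathcal D^k\mathcal D^{k'}\subset\mathcal D^{k+k'},\qquad [P,\mathcal D^k]\subset h^{1-\delta}\mathcal D^{k+1}.
\end{equation}
The second inclusion holds because in every term of the commutator at least one $h\partial$ falls on a coefficient.

For $d\in\Z$ let $\mathcal T^d$ be the class of families $T=T(\theta;h)$ that for every $N$ can be written as
\begin{equation}\label{eq:T}
T=\sum_{a=0}^{a_N}D_aR^a+E,\qquad D_a\in\mathcal D^{2a+d},
\end{equation}
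where $a_N$ is independent of $h$ and $\norm{E}_{H_h^{\sigma+d}\to H_h^\sigma}=O(h^N)$ for each $\sigma\in\Z$.

\begin{lemma}\label{lem:alg}
One has $\mathcal T^d\mathcal T^{d'}\subset\mathcal T^{d+d'}$. If $V\in h^2\mathcal D^0$, then $(P+V+\theta)^{-1}\in\mathcal T^{-2}$.
\end{lemma}

\begin{proof}
The definition gives $\mathcal D^k\mathcal T^d\subset\mathcal T^{d+k}$ and $\mathcal T^dR\subset\mathcal T^{d-2}$. Let $D\in\mathcal D^k$ and write $\ad D=[P,D]$. Iterating the identity $RD=DR-R(\ad D)R$ yields
\[
RD=\sum_{j<K}(-1)^j(\ad^jD)R^{j+1}+(-1)^KR(\ad^KD)R^K .
\]
By \eqref{eq:comm} we have $\ad^jD\in h^{(1-\delta)j}\mathcal D^{k+j}$. In particular the last term is $O(h^{(1-\delta)K})$ from $H_h^{\sigma+k-2}$ to $H_h^\sigma$. Thus $RD\in\mathcal T^{k-2}$, and it follows that $R\mathcal T^d\subset\mathcal T^{d-2}$. These inclusions and \eqref{eq:T} prove the first claim. The second follows from the first and from the Neumann series
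\[
(P+V+\theta)^{-1}=\sum_{j<N}(-RV)^jR+O_{H_h^{\sigma-2}\to H_h^\sigma}(h^{2N}). \qedhere
\]
\end{proof}

\begin{proposition}\label{prop:local}
Let $Q$ be a differential operator, independent of $\theta$, of the local form $\sum_{|\alpha|\le k}a_\alpha(x;h)(h\partial)^\alpha$ with continuous and uniformly bounded coefficients. If $T\in\mathcal T^d$ and $d+k\le-2m$, then $h^n\tr(QT)$ is local.
\end{proposition}

\begin{proof}
Write $T$ as in \eqref{eq:T}. The operator $Q(P+1)^{-k/2}$ is uniformly bounded on $L^2$, and $(P+1)^{k/2}E$ is $O(h^N)$ from $L^2$ to $H_h^{2m}$. By \eqref{eq:schatten} we get $h^n\tr(QE)=O(h^N)$.

Each $QD_aR^a$ is a finite sum of operators $w\psi(h\partial)^\alpha R^a$. Here $\psi$ is a fixed smooth cutoff in a chart, $|\alpha|\le2a-2m$, and $w$ is a uniformly bounded continuous function independent of $\theta$. With $\hbar=h\theta^{-1/2}$ we have
\[
\psi(h\partial)^\alpha R^a=\theta^{|\alpha|/2-a}\,\psi(\hbar\partial)^\alpha(1-\hbar^2\Delta_{g_0})^{-a}.
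\]
Apply Lemma \ref{lem:calc} with $\hbar$ as the small parameter. It gives functions $b_j$, independent of $h$ and $\theta$, such that
\[
h^n\tr\big(w\psi(h\partial)^\alpha R^a\big)=\sum_{j<N}\theta^{(|\alpha|-2a+n-j)/2}\,h^j\int_Mw\,b_j\dif V+O(h^N).
\]
The sum belongs to $\mathcal L_J$ for some $J$ independent of $h$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

In this section we deduce the main results from Theorem \ref{thm:trace}. The proof of that theorem uses only Sections \ref{sec:prelim} and \ref{sec:local}.

\subsection{Metrics that detect one value of the potential}

Let $\mathcal K\subset C(M)$ be bounded, let $x\in M$, and let $k\ge1$ be an integer. We define $\mathcal U(\mathcal K,x,k)$ as the set of $g\in\mathcal M^r$ for which there is a function $f$ of the form \eqref{eq:test}, with all $z_l>k+\sup_{\mathcal K}\norm{q}_{L^\infty}$, such that
\begin{equation}\label{eq:U}
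\sup_{|\lambda|\le k}|f(\lambda)|<\frac1k,\qquad \sup_{q\in\mathcal K}|\mathcal E_f(g,q)-q(x)|<\frac1k .
\end{equation}

\begin{proposition}\label{prop:dense}
Suppose that $r<\infty$ and $\mathcal K$ is bounded in $C^s(M)$ for some $s>r-1$, or that $r=\infty$ and $\mathcal K$ is bounded in $C^\infty(M)$. Then $\mathcal U(\mathcal K,x,k)$ is open and dense in $\mathcal M^r$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:cont}, a function $f$ that works for $g$ also works for all nearby metrics. So the set is open.

Let $r<\infty$. After decreasing $s$ we may assume that $r-1<s<r$. Fix $\kappa$ with $r<\kappa<s+1$. Smooth metrics are dense in $\mathcal M^r$, so it is enough to approximate a smooth metric $g_0$.

Choose $y\ne x$ close to $x$, and choose $S\in C^\infty(M;\R)$ equal to $2\operatorname{dist}_{g_0}(y,\cdot)$ in a neighborhood $U$ of $x$. Then $|\df S|=2$ in $U$. As $\mathcal K$ is equicontinuous, there is $\chi\in C_c^\infty(U;\R)$ with $\int\chi^2\dif V_{g_0}=1$ and with support so close to $x$ that
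\[
\Big|\int_Mq\chi^2\dif V_{g_0}-q(x)\Big|\le\frac1{2k},\qquad q\in\mathcal K.
\]
Apply Theorem \ref{thm:trace} with $B=k+\sup_{\mathcal K}\norm{q}_{C^s}$. For small $h$ the metric
\[
g_h=\big(1+h^\kappa\chi\cos(S/h)\big)^{-2}g_0
\]
and the function $f_h$ of that theorem satisfy \eqref{eq:U}. The function $f_h$ has the form \eqref{eq:test} with $z_l\ge h^{-2}$. Hence $g_h\in\mathcal U(\mathcal K,x,k)$ for small $h$. Density follows since $\norm{g_h-g_0}_{C^r}=O(h^{\kappa-r})$.

If $\mathcal K$ is bounded in $C^\infty(M)$, this argument applies with every finite $r$, and the metrics $g_h$ are smooth. Each neighborhood of $g_0$ in $\mathcal M^\infty$ contains all smooth metrics that are close enough to $g_0$ in some $C^r$ norm. This settles the case $r=\infty$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main}--\ref{thm:smooth}}

Let $X\subset M$ be countable and dense, and let $\mathcal K_{s,k}$ be the closed ball of radius $k$ in $C^s(M)$. Define
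\[
\mathcal R^r:=\bigcap\,\mathcal U(\mathcal K_{s,k},y,k),
\]
where the intersection is over rational $s\in(r-1,r)$, points $y\in X$ and integers $k\ge1$. This set is residual by Proposition \ref{prop:dense}.

Let $g\in\mathcal R^r$, $x\in M$ and $s>r-1$. We may decrease $s$ to a rational number in $(r-1,r)$. Take $x_k\in X$ with $x_k\to x$, and let $f_k$ satisfy \eqref{eq:U} for $(\mathcal K_{s,k},x_k,k)$. Then $f_k\to0$ uniformly on bounded sets. For $k\ge\norm{q}_{C^s}$ we have
\[
|\mathcal E_{f_k}(g,q)-q(x)|\le\frac1k+|q(x_k)-q(x)|.
\]
This proves Theorem \ref{thm:rec}.

Suppose now that $q_1,q_2\in C^s(M)$ are almost isospectral on $(M,g)$. Then there are finitely many numbers $\mu_i,\nu_i\in\Cx$, independent of $k$, such that for large $k$
\[
\mathcal E_{f_k}(g,q_1)-\mathcal E_{f_k}(g,q_2)=\sum_if_k(\mu_i)-\sum_if_k(\nu_i).
\]
The right side tends to zero and the left side tends to $q_1(x)-q_2(x)$. Since $x$ is arbitrary, Theorem \ref{thm:main} follows.

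For Theorem \ref{thm:smooth}, write $\mathcal Q$ as an increasing union of bounded sets $\mathcal K_k\subset C^\infty(M)$. Let $\mathcal R_{\mathcal Q}$ be the intersection of the sets $\mathcal U(\mathcal K_k,y,k)\subset\mathcal M^\infty$ over $y\in X$ and $k\ge1$. It is residual by Proposition \ref{prop:dense}. The argument above gives \eqref{eq:rec} for $g\in\mathcal R_{\mathcal Q}$ and $q\in\mathcal Q$, and hence uniqueness. \qed

\subsection{Proof of Theorem \ref{thm:open}}

Let $\mathcal K$ be the closed ball of radius $2B$ in the complex Banach space $C^s(M)$. Since $s>0$, there are finitely many points $x_i\in M$ such that
\begin{equation}\label{eq:net}
\norm{p}_{L^\infty}\le\max_i|p(x_i)|+\frac1{4B}\norm{p}_{C^s},\qquad p\in C^s(M).
\end{equation}
The set $\mathcal U=\bigcap_i\mathcal U(\mathcal K,x_i,4)$ is open and dense. Let $g\in\mathcal U$ and let $f_i$ be the corresponding functions in \eqref{eq:U}. The maps
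\[
e_i(q)=\mathcal E_{f_i}(g,q)-q(x_i)
\]
are holomorphic by Lemma \ref{lem:cont}, and $|e_i|\le1/4$ on $\mathcal K$. By Cauchy's estimate they are Lipschitz with constant $1/(4B)$ on the ball of radius $B$.

Let $q_1,q_2$ be as in the theorem and put $p=q_1-q_2$. Isospectrality gives $p(x_i)=e_i(q_2)-e_i(q_1)$. Combining this with \eqref{eq:net} and \eqref{eq:freq} we obtain
\[
\norm{p}_{L^\infty}\le\frac1{2B}\norm{p}_{C^s}\le\frac12\norm{p}_{L^\infty}.
\]
Therefore $p=0$. \qed

\section{A trace formula for oscillating metrics}\label{sec:trace}

It remains to prove the formula used in Proposition \ref{prop:dense}. Its essential feature is that the metric and the test function do not depend on the potential.

\begin{theorem}\label{thm:trace}
Let $g_0$ be a smooth metric on $M$. Let $s>0$ be noninteger, $0<\kappa<s+1$ and $B>0$. Suppose that $S\in C^\infty(M;\R)$ satisfies $|\df S|_{g_0}=2$ in an open set $U$, and that $\chi\in C_c^\infty(U;\R)$. Put
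\[
g_h=\big(1+h^\kappa\chi\cos(S/h)\big)^{-2}g_0 .
\]
Then there are $\varepsilon>0$ and finitely many $\theta_l\in[1,2]$ and $c_l\in\Cx$, all independent of $h$, such that the function
\[
f_h(\lambda)=h^{n-2-2\kappa}\sum_lc_l(h^2\lambda+\theta_l)^{-m}
\]
satisfies
\begin{alignat}{2}
\mathcal E_{f_h}(g_h,q)&=\int_Mq\chi^2\dif V_{g_0}+O(h^\varepsilon)\qquad&&\text{uniformly for }\norm{q}_{C^s}\le B,\label{eq:trace}\\
f_h(\lambda)&=O(h^\varepsilon)&&\text{uniformly for }|\lambda|\le B.\label{eq:small}
\end{alignat}
\end{theorem}

We first reduce the theorem to three lemmas, and then prove the lemmas.

\subsection{Expansion of the trace}

Choose $\delta\in(0,1)$ with $\kappa<1+\delta s$, and set
\begin{equation}\label{eq:eps}
\varepsilon=\min\{1,\ s,\ \kappa,\ 1+\delta s-\kappa\}.
\end{equation}
We use the notation of Sections \ref{sec:prelim} and \ref{sec:local} with this $\delta$. All estimates below are uniform for $\norm{q}_{C^s}\le B$ and $\theta\in[1,2]$. We write $\Phi_1\equiv\Phi_2$ when $\Phi_1-\Phi_2$ is local. We also put
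\[
t=h^\kappa,\qquad u=\chi\cos(S/h),\qquad \rho=1+tu,\qquad\text{so that}\quad g_h=\rho^{-2}g_0.
\]

The map $w\mapsto\rho^{n/2}w$ is unitary from $L^2(M,g_0)$ to $L^2(M,g_h)$. With $\gamma=\rho^{1-n/2}$, integration by parts gives
\[
\int_M|\df(\rho^{n/2}w)|_{g_h}^2\dif V_{g_h}=\int_M\gamma^2|\df(\rho w/\gamma)|^2\dif V
=\int_M\Big(|\df(\rho w)|^2+\frac{\Delta_{g_0}\gamma}{\gamma}\rho^2|w|^2\Big)\dif V .
\]
Hence $h^2H_{g_h,q}$ is unitarily equivalent to
\[
\rho P\rho+\frac{n-2}2\,\rho\,(P\rho)+\frac{n(n-2)}4|h\,\df\rho|^2+h^2q=P+A+h^2q .
\]
Here $(P\rho)$ means multiplication by the function $P\rho$, while products without parentheses are compositions of operators. We have $A=tA_1+t^2A_2$, where
\begin{equation}\label{eq:A}
A_1=uP+Pu+\frac{n-2}2(Pu),\qquad A_2=uPu+\frac{n-2}2\,u\,(Pu)+\frac{n(n-2)}4|h\,\df u|^2 .
\end{equation}
In terms of $h\partial$, the operators $A_1$ and $A_2$ have order two and uniformly bounded coefficients.

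For a bounded operator $X\colon H_h^2\to L^2$ write $\norm{X}=\norm{XR}_{L^2\to L^2}$. When $\norm{X}<1$ define
\[
G_\theta(X):=h^n\tr(P+X+\theta)^{-m}=h^n\tr\big[\big(R(1+XR)^{-1}\big)^m\big].
\]
We often omit the index $\theta$. The function $G$ is holomorphic, and by \eqref{eq:schatten} it is uniformly bounded for $\norm{X}\le3/4$. Cauchy's estimates bound its Fr\'echet derivatives:
\begin{equation}\label{eq:cauchy}
|G^{(k)}(X)(Y_1,\dots,Y_k)|\le C_k\norm{Y_1}\cdots\norm{Y_k},\qquad \norm{X}\le1/2,
\end{equation}
with $C_k$ independent of $h$. Cyclicity of the trace gives
\begin{equation}\label{eq:dG}
G'(X)Y=-mh^n\tr\big(Y(P+X+\theta)^{-m-1}\big).
\end{equation}
The linear and quadratic terms in the expansion of $(P+X+\theta)^{-m-1}$ at $X=0$ are
\begin{equation}\label{eq:T12}
T_1(X)=-\sum_{a+b=m+2}R^aXR^b,\qquad T_2(X)=\sum_{a+b+c=m+3}R^aXR^bXR^c,
\end{equation}
where $a,b,c\ge1$. Note that $\norm{A}=O(t)$.

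The first lemma shows that only the part of the trace that is linear in $q$ matters.

\begin{lemma}\label{lem:nonlin}
One has $G(A+h^2q)-G(A)\equiv h^2G'(A)q+O(t^2h^{2+\varepsilon})$.
\end{lemma}

To describe this part, let $\phi(z)=(z+\theta)^{-m-1}$ and denote divided differences by square brackets, so that $\phi[z,z']=(\phi(z)-\phi(z'))/(z-z')$. For a unit vector $e\in\R^n$ and $\eta\in\R^n$ put
\[
a_\pm=|\eta\pm e|^2,\qquad v(\eta)=a_++a_-+2(n-2)=2(|\eta|^2+n-1).
\]
Define
\begin{equation}\label{eq:F}
F_1(\theta)=\int_{\R^n}v(\eta)\,\phi[a_+,a_-]\dif\eta,\qquad F_2(\theta)=\int_{\R^n}v(\eta)^2\,\phi'[a_+,a_-]\dif\eta .
\end{equation}
Both integrands are $O(|\eta|^{-2m-2})$ at infinity, and the integrals do not depend on $e$.

\begin{lemma}\label{lem:lin}
One has
\[
G'(A)q\equiv-\frac m{(2\pi)^n}\Big(tF_1(\theta)\int_Mqu\dif V+\frac{t^2}4F_2(\theta)\int_Mq\chi^2\dif V\Big)+O(t^2h^\varepsilon).
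\]
\end{lemma}

The last lemma lets us separate the term containing $\chi^2$ from all the others. It is the only place where we use $n\ge2$.

\begin{lemma}\label{lem:indep}
For every $J$, the restriction of $F_2$ to $[1,2]$ does not belong to $\mathcal L_J+\Cx F_1$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
Fix an integer $N\ge2+2\kappa+\varepsilon$. By Lemmas \ref{lem:nonlin} and \ref{lem:lin} there is a $J$ such that
\begin{equation}\label{eq:total}
G_\theta(A+h^2q)-G_\theta(A)=\Phi_{h,q}(\theta)-\frac{mt^2h^2}{4(2\pi)^n}F_2(\theta)\int_Mq\chi^2\dif V+O(t^2h^{2+\varepsilon}),
\end{equation}
where $\Phi_{h,q}$ belongs to the finite dimensional space $\mathcal V=\mathcal L_J+\Cx F_1$. We may assume that $J\ge2(m+N)$.

Point evaluations span the dual of any finite dimensional space of functions. By Lemma \ref{lem:indep} we can therefore find finitely many $\theta_l\in[1,2]$ and $c_l\in\Cx$ with
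\[
\sum_lc_l\Phi(\theta_l)=0\quad\text{for all }\Phi\in\mathcal V,\qquad \sum_lc_lF_2(\theta_l)=-\frac{4(2\pi)^n}m .
\]
By Lemma \ref{lem:cont} and the unitary equivalence above,
\[
\mathcal E_{f_h}(g_h,q)=t^{-2}h^{-2}\sum_lc_l\big(G_{\theta_l}(A+h^2q)-G_{\theta_l}(A)\big).
\]
Inserting \eqref{eq:total} gives \eqref{eq:trace}.

For $|\lambda|\le B$, Taylor's formula shows that $(h^2\lambda+\theta)^{-m}$ differs by $O(h^{2N})$ from a linear combination of the functions $\theta^{-m-j}$ with $0\le j<N$. These functions lie in $\mathcal V$. Thus $f_h(\lambda)=O(h^{n-2-2\kappa+2N})$, which implies \eqref{eq:small}.
\end{proof}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma \ref{lem:nonlin}]
Split $q=q^\flat+q^\sharp$ as in Lemma \ref{lem:holder}(a), and put $V=h^2q^\flat$ and $W=h^2q^\sharp$. Then
\[
V\in h^2\mathcal D^0,\qquad \norm{V}=O(h^2),\qquad \norm{W}=O(h^{2+\delta s}).
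\]
Let
\[
\mathcal N(X,Y)=G(X+Y)-G(X)-G'(X)Y=\int_0^1(1-\tau)G''(X+\tau Y)(Y,Y)\dif\tau .
\]
We have to estimate $\mathcal N(A,V+W)$. For small $X$ and $Y$, \eqref{eq:cauchy} gives
\[
\partial_X^2\mathcal N=O(\norm{Y}^2),\qquad\partial_X\partial_Y\mathcal N=O(\norm{Y}),\qquad\partial_Y^2\mathcal N=O(1).
\]
Consider $\nu(\tau)=\mathcal N(\tau A,V+\tau W)$ for $0\le\tau\le1$. The bounds above yield
\begin{align*}
|\nu''(\tau)|&\le C\big(t^2h^4+th^{4+\delta s}+h^{4+2\delta s}\big)\\
&=Ct^2h^2\big(h^2+h^{2+\delta s-\kappa}+h^{2(1+\delta s-\kappa)}\big).
\end{align*}
By \eqref{eq:eps} it follows that $\nu(1)=\nu(0)+\nu'(0)+O(t^2h^{2+\varepsilon})$. Here
\begin{align*}
\nu(0)&=G(V)-G(0)-G'(0)V,\\
\nu'(0)&=G'(V)(A+W)-G'(0)(A+W)-G''(0)(V,A).
\end{align*}

We check that all six terms are local. By Lemma \ref{lem:alg}, the terms $G(V)$ and $G(0)$ have the form $h^n\tr T$ with $T\in\mathcal T^{-2m}$. By \eqref{eq:dG}, each of the other four is a constant multiple of $h^n\tr(QT)$, where $Q$ is one of $V$, $A+W$, $A$, and $T$ is one of
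\[
R^{m+1},\qquad(P+V+\theta)^{-m-1},\qquad T_1(V).
\]
These operators $T$ belong to $\mathcal T^{-2m-2}$ by Lemma \ref{lem:alg}. The operators $Q$ have order at most two and continuous, uniformly bounded coefficients. So Proposition \ref{prop:local} applies to each term.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lin}]
Taylor's formula and \eqref{eq:cauchy}--\eqref{eq:T12} give
\begin{equation}\label{eq:taylor}
G'(A)q=-mh^n\tr\Big(q\big[R^{m+1}+tT_1(A_1)+t^2T_1(A_2)+t^2T_2(A_1)\big]\Big)+O(t^3).
\end{equation}
We have $t^3\le t^2h^\varepsilon$. The term with $R^{m+1}$ is local by Proposition \ref{prop:local}.

In the other three terms we move the oscillating factors to the left. By \eqref{eq:A},
\[
A_1=\sum_{\pm}e^{\pm\I S/h}A_1^\pm,\qquad A_2=\sum_{\ell\in\{0,\pm2\}}e^{\I\ell S/h}A_2^\ell,
\]
where $A_1^\pm$ and $A_2^\ell$ are regular differential operators of order two with coefficients supported in $\supp\chi$. On $U$ write $\df S=2e$, so that $|e|=1$. Then
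\begin{equation}\label{eq:symb}
\sigma(A_1^\pm)=\frac\chi2\big(|\xi|^2+|\xi\pm2e|^2+2(n-2)\big)=\frac\chi2\,v(\xi\pm e).
\end{equation}
If $D$ is a regular differential operator, so is $e^{-\I\ell S/h}De^{\I\ell S/h}$, and its principal symbol is $\sigma(D)(x,\xi+\ell\,\df S)$. In particular, Lemma \ref{lem:calc}(a) gives
\[
Re^{\I\ell S/h}=e^{\I\ell S/h}R_\ell,\qquad R_\ell\in\Psi^{-2},\qquad\sigma(R_\ell)=(|\xi+\ell\,\df S|^2+\theta)^{-1}.
\]
Thus each of $T_1(A_1)$, $T_1(A_2)$ and $T_2(A_1)$ is a finite sum of operators $e^{\I\ell S/h}T$, where $T\in\Psi^{-2m-2}$ is a product containing a regular differential operator supported in $\supp\chi$. For such $T$, Lemmas \ref{lem:calc}(b) and \ref{lem:holder}(b) give
\begin{equation}\label{eq:osc}
h^n\tr(qe^{\I\ell S/h}T)=\frac1{(2\pi)^n}\int_Mqe^{\I\ell S/h}\int_{T_x^*M}\sigma(T)\dif\xi\dif V+
\begin{cases}O(h),&\ell=0,\\ O(h^{1+s}),&\ell\ne0.\end{cases}
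\end{equation}
If $\ell\neq0$, the whole right side is $O(h^s)$. We will also use the identities
\begin{align*}
\phi[z_1,z_2]&=-\sum_{a+b=m+2}(z_1+\theta)^{-a}(z_2+\theta)^{-b},\\
\phi[z_1,z_2,z_3]&=\sum_{a+b+c=m+3}(z_1+\theta)^{-a}(z_2+\theta)^{-b}(z_3+\theta)^{-c},
\end{align*}
in which $a,b,c\ge1$.

\smallskip
\emph{The term $T_1(A_1)$.} We have $T_1(A_1)=\sum_\pm e^{\pm\I S/h}T^\pm$ with $T^\pm=-\sum R_{\pm1}^aA_1^\pm R^b$. In the variable $\eta=\xi\pm e$, the principal symbol of $T^\pm$ is $\frac12\chi\,v(\eta)\,\phi[a_+,a_-]$ by \eqref{eq:symb}. Hence \eqref{eq:osc} gives
\[
t\,h^n\tr(qT_1(A_1))=\frac{tF_1(\theta)}{(2\pi)^n}\int_Mqu\dif V+O(th^{1+s}).
\]
The error satisfies $th^{1+s}=t^2h^{1+s-\kappa}\le t^2h^\varepsilon$.

\smallskip
\emph{The term $T_1(A_2)$.} The parts with $\ell=\pm2$ contribute $O(h^s)$. Since $A_2^0\in\mathcal D^2$, Lemma \ref{lem:alg} shows that $T_1(A_2^0)\in\mathcal T^{-2m-2}$. Proposition \ref{prop:local} then gives
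\[
h^n\tr(qT_1(A_2))\equiv O(h^s).
\]

\smallskip
\emph{The term $T_2(A_1)$.} Again the parts with $\ell=\pm2$ contribute $O(h^s)$. The part with $\ell=0$ is
\[
\sum_\pm\ \sum_{a+b+c=m+3}R^a\big(e^{\mp\I S/h}A_1^\mp e^{\pm\I S/h}\big)R_{\pm1}^bA_1^\pm R^c .
\]
By \eqref{eq:symb}, the operator in parentheses and $A_1^\pm$ both have principal symbol $\frac12\chi\,v(\xi\pm e)$. So in the variable $\eta=\xi\pm e$, the inner sum has principal symbol
\[
\tfrac14\chi^2\,v(\eta)^2\,\phi[a_\mp,a_\pm,a_\mp].
\]
Now $\phi[a_-,a_+,a_-]+\phi[a_+,a_-,a_+]=\phi'[a_+,a_-]$. Therefore \eqref{eq:osc} gives
\[
h^n\tr(qT_2(A_1))=\frac{F_2(\theta)}{4(2\pi)^n}\int_Mq\chi^2\dif V+O(h+h^s).
\]

Substituting these three results in \eqref{eq:taylor} proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:indep}]
We continue $F_1$ and $F_2$ analytically and compare their growth near $\theta=-1$. Since $a_\pm=|\eta|^2+1\pm2\eta\cdot e$, for $\psi=\phi$ and for $\psi=\phi'$ we have
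\[
\psi[a_+,a_-]=\frac12\int_{-1}^1\psi'\big(|\eta+\tau e|^2+1-\tau^2\big)\dif\tau .
\]
Put $\zeta=\eta+\tau e$ and $y=\theta+1-\tau^2$. Then for $k=1,2$ the function $F_k$ is a nonzero constant multiple of
\[
\int_{-1}^1\int_{\R^n}\big(|\zeta-\tau e|^2+n-1\big)^k\big(|\zeta|^2+y\big)^{-m-1-k}\dif\zeta\dif\tau .
\]
Expand the first factor in powers of $\zeta$. The terms of odd degree integrate to zero. Rescaling $\zeta$ by $y^{1/2}$ in the others, we find
\begin{equation}\label{eq:Fk}
F_k(\theta)=\sum_{j=0}^k\int_{-1}^1p_{k,j}(\tau)\,(\theta+1-\tau^2)^{j-\mu_k}\dif\tau,\qquad\mu_k=m+1+k-\frac n2 .
\end{equation}
Here the $p_{k,j}$ are polynomials, and $p_{k,0}$ is a nonzero multiple of $(\tau^2+n-1)^k$. As $n\ge2$, we have $p_{2,0}(0)\ne0$. Note also that $\mu_k-j>1$ in every term.

With the principal branch of the power, \eqref{eq:Fk} extends $F_k$ holomorphically to $\Cx\setminus(-\infty,0]$. Take $\theta=-1+\I\beta$ with $\beta\to0^+$. If $p$ is a polynomial and $\mu>1$, then the substitution $\tau=\beta^{1/2}\omega$ and dominated convergence give
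\[
\beta^{\mu-1/2}\int_{-1}^1p(\tau)(\I\beta-\tau^2)^{-\mu}\dif\tau\ \longrightarrow\ p(0)\int_\R(\I-\omega^2)^{-\mu}\dif\omega .
\]
The last integral is not zero. Indeed, $(\I-\omega^2)^{-\mu}=e^{-\I\pi\mu}(\omega^2-\I)^{-\mu}$, and the formula
\[
\int_\R(\omega^2+z)^{-\mu}\dif\omega=\frac{\sqrt\pi\,\Gamma(\mu-\frac12)}{\Gamma(\mu)}\,z^{1/2-\mu}
\]
holds for $z>0$ and hence, by analytic continuation, for $z=-\I$. Since $\mu_1=\mu_2-1$, we conclude that
\[
\lim_{\beta\to0^+}\beta^{\mu_2-1/2}F_2(-1+\I\beta)\ne0,\qquad\lim_{\beta\to0^+}\beta^{\mu_2-1/2}F_1(-1+\I\beta)=0 .
\]

Suppose that $F_2=cF_1+\Phi$ on $[1,2]$, with $c\in\Cx$ and $\Phi\in\mathcal L_J$. This identity extends to $\Cx\setminus(-\infty,0]$. But $\Phi(-1+\I\beta)$ stays bounded as $\beta\to0^+$, which contradicts the two limits above.
\end{proof}

\begin{remark}
When $n=1$ one has $v(\eta)=2\eta^2$ and $a_+-a_-=4\eta e$. The denominators of the divided differences in \eqref{eq:F} then cancel, and $F_1$, $F_2$ are combinations of powers of $\theta$. This agrees with the fact that on a circle the oscillating factor can be removed by a change of variable.
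\end{remark}

\end{document}
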